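\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\begin{document}

\begin{center}
\large\bf Uniruled fibrations on Fano hypersurfaces\\ of higher index
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
We show that if a very general Fano hypersurface of dimension $M$ and index $r\leq 10^{-13}M$ is fibred into uniruled varieties by a rational map, then the base has dimension at most $r-1$. This is the sharp bound conjectured by Pukhlikov, in a range of indices growing linearly with the dimension.

Bibliography: 20 titles.
\end{quote}

\section*{Introduction}

{\bf 0.1. Statement of the main result.} A birationally superrigid Fano variety, such as the complete intersections of index one treated in \cite{EP}, has no non-trivial structure of a rationally connected fibre space. In higher index such structures do exist. Let $V\subset\PP^{M+1}$ be a non-singular complex hypersurface of degree $d$ and index
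$$r=M+2-d\geq 1.$$
A general linear projection $V\dashrightarrow\PP^{r-1}$ fibres $V$ into Fano hypersurfaces. Pukhlikov \cite{P16} conjectured that if $V$ is general and $d$ is at least about $M/2$, then no rationally connected fibration on $V$ has a base of larger dimension, and he proved this for $r=2$ and large $M$. We say that $V$ is {\it very general} if the coefficients of its equation are algebraically independent over ${\mathbb Q}$.

{\bf Theorem 0.1.} {\it Let $V$ be a very general hypersurface of index $r\geq1$ and dimension $M\geq10^{13}r$. Then for every dominant rational map $V\dashrightarrow S$ with uniruled general fibre
$$\dim S\leq r-1.$$}

In particular, the fibres of any Mori fibre space birational to $V$ have dimension at least $d-1$. We prove the following more precise claim.

{\bf Theorem 0.2.} {\it Let $V$ be as in Theorem 0.1, let $1\leq s\leq r$, and let $h_1,\dots,h_s\in{\mathbb C}(V)$ be algebraically independent. Let $Y\to V$ be a non-singular projective model on which the $h_i$ are morphisms to $\PP^1$. If $C\subset Y$ is a general member of a covering family of rational curves on which all $h_i$ are constant, then
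$$(K_{Y/V}\cdot C)\geq s\deg C,$$
where the degree is taken with respect to a hyperplane section of $V$.}

The curve $C$ is free, so $(K_Y\cdot C)<0$, that is, $(K_{Y/V}\cdot C)<r\deg C$. Hence no such family exists for $s=r$, and Theorem 0.1 follows. General linear projections give equality in Theorem 0.2.

{\bf Remark 0.1.} The constant $10^{13}$ has not been optimized, but our method does not reach the whole range of the conjecture. We also do not describe the fibrations with $\dim S=r-1$.\vspace{0.2cm}

{\bf 0.2. The degeneration.} Set
$$N=M+1,\quad p=10007,\quad d=pb+j\ \ (0\leq j<p),\quad \lambda=\lfloor20N/p^2\rfloor.$$
The number $p$ is prime, $b\leq N/p$ and $4p^3r\leq N$. Let $f,g$ be forms of degrees $d,b$ in $x_0,\dots,x_N$ with indeterminate coefficients, and let $\Omega_0$ be the algebraic closure of the field generated by these coefficients over ${\mathbb Q}$. Extend the $p$-adic Gauss valuation to $\Omega_0$, with valuation ring $\OO_0$ and residue field $k$. The coefficients remain algebraically independent in $k$. Consider
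$${\mathcal X}=\{g(x)=py,\ \ x_0^jy^p=f(x)\}\subset\Aff^{N+2}_{\OO_0},\qquad\deg y=b.$$
The generic fibre is the cone over the hypersurface $\{x_0^jg^p=p^pf\}$, whose coefficients are algebraically independent. By spreading out, it suffices to prove Theorem 0.2 for this hypersurface over $\Omega_0$, which we denote by $V$ from now on.

The special fibre $\widehat X$ is an integral complete intersection of dimension $N$. We write $X$ for the corresponding projective variety. The field $k(X)$ is obtained by adjoining a $p$-th root of $f/x_0^d$ to the function field of the non-singular hypersurface
$$Z=\{g=0\}\subset\PP^N_k.$$

Let $k_1\supset k$ be algebraically closed, and let $F\subset Z\otimes k_1$ be an irreducible subvariety not contained in $\{x_0=0\}$. When we work with a prime divisor $E$ over $F$, we normalize the coordinates so that all $x_i$ are regular along $E$ and one of them equals 1. The order of a vector is the least order of its coordinates. The order of a differential form is computed on a normal model containing $E$ as a divisor. Set
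$$\nu(E)=\ord_Ex_0,\qquad\beta(E)=\ord_E\eta,\quad\mbox{where }\ \eta=x_0\,df-jf\,dx_0,$$
$$\ell(E)=\frac{p-1}{p}\beta(E)-\frac{p-1-j}{p}\nu(E).$$
(If $\eta|_F=0$, then $\ell=+\infty$.) Let $\widehat a(E)$ be the Mather discrepancy, that is, the order of the ideal of maximal minors of the differential of the map from the model to $\PP^N$. For $F=Z$ it is the usual discrepancy $a(E)$.

A {\it weight system} on $F$ assigns a number $\mu(E)\geq0$ to each prime divisor of some normal projective model of $F$, in such a way that
$$\sum\mu(E)\ord_Eh=0\ \mbox{ for all }h\in k_1(F)^*,\qquad\sum\mu(E)\nu(E)=1.$$
It defines a degree on divisor classes of that model. It also defines the {\it height}
$$\hgt\xi=-\sum\mu(E)\ord_E\xi\geq0$$
of a non-zero vector $\xi$ with coordinates in $k_1(F)$ or in its perfect closure. Proportional vectors have the same height.

Let $U$ be the space of linear forms in $x_0,\dots,x_N$. If $F$ has codimension $s$ in $Z$, we denote by $\pi\in\Lambda^{s+1}U\otimes k_1(F)$ the Pl\"ucker vector of the conormal space of $F$ in $\PP^N$. It defines the Gauss map of $F$. We say that $F$ is {\it admissible} if $1\leq s\leq r$ and the following conditions hold.

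(A1) The generic point of $F$ lies over the generic point of $Z$.

(A2) $F$ is covered by an irreducible family of lines such that the lines through the generic point form a family of dimension $>\frac34N-2$, and the Gauss map has degree at most $b-1+\lambda$ on a general line of the family.\vspace{0.2cm}

{\bf 0.3. The structure of the proof.} Theorem 0.2 follows from two independent claims.

{\bf Theorem 0.3.} {\it If Theorem 0.2 is false, then there are an admissible subvariety $F$ and a weight system on it such that
$$\hgt\pi+\sum\mu(E)\bigl(\widehat a(E)-\ell(E)\bigr)<b-1.$$}

{\bf Theorem 0.4.} {\it For every admissible subvariety $F$ and every weight system on it
$$\hgt\pi+\sum\mu(E)\bigl(\widehat a(E)-\ell(E)\bigr)\geq b-1.$$}

In Section 1 we specialize the curve $C$ to a weight system on $Z$. We use jet schemes for this, so that neither resolution of singularities nor the minimal model program is needed in characteristic $p$. In Section 2 we show that the generic fibre of the specialized fibration is admissible, and obtain Theorem 0.3. Theorem 0.4 is proved in Section 3. Its main ingredient is a count of parameters, which bounds the tangency of $F$ with the equations $f$ and $g$.\vspace{0.2cm}

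{\bf 0.4. Historical remarks.} For $r=1$ Theorem 0.1 follows from birational superrigidity \cite{IM,P98,dF13}, and for $r=2$ from \cite{P16}. Related problems for higher index were posed by de Fernex \cite{dF14}. The appendix to \cite{Zhuang} excludes, for a fixed index and large dimension, maximal singularities of linear systems whose base locus has large codimension. All these results use the method of maximal singularities, which plays no role below.

Degeneration to an inseparable cover, based on a construction of Mori, is Koll\'ar's method \cite{Ko}. He used it to exclude rulings and conic bundles; see \cite{Fi} for recent improvements and \cite{CCJS} for fibrations into curves of higher genus. The correspondence between valuations and cylinders of arcs is due to \cite{ELM}, and to \cite{Zhu} in characteristic $p$. Our way of lifting jets to arcs in families is borrowed from Drinfeld \cite{Dr}. Breaking a curve at many points at once goes back to \cite{MM} and was made optimal in \cite{JLR}. The division by $dg$ in Section 3 is a form of the de Rham--Saito lemma \cite{Sa}.

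\section{Specialization to characteristic $p$}

In this section and the next we assume that Theorem 0.2 is false. We compute discrepancies on $X$ (Subsection 1.1), replace the curve $C$ by its jet along the base locus (Subsection 1.2), and extract valuations from the reduction of that jet (Subsection 1.3). They give a weight system on $Z$ (Subsection 1.4).\vspace{0.2cm}

{\bf 1.1. Discrepancies on the inseparable cover.} Let $\widehat\omega$ be the residue $N$-form on the complete intersection $\widehat X$. It is homogeneous of degree $r$. For a prime divisor $E'$ over $X$, choose a coordinate $x_i$ of least order along $E'$ and write $\widehat\omega=x_i^r\,d\log x_i\wedge\omega_i$, where $\omega_i$ is a rational top form on $X$. Set $a(E')=\ord_{E'}\omega_i$.

{\bf Lemma 1.1.} {\it If $\ord_{E'}$ restricts to $\kappa\ord_E$ on $k(Z)$, then $a(E')=\kappa(a(E)-\ell(E))$.}

{\bf Proof.} In the chart $x_i=1$ we have $y^p=\phi=f/x_0^j$. For a top form $\omega=d\phi\wedge\omega'$ on $Z$ set $\omega\,dy/d\phi=dy\wedge\omega'$. We claim that
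$$\frac1\kappa\ord_{E'}\left(\omega\frac{dy}{d\phi}\right)=\ord_E\omega-\frac{p-1}p\ord_Ed\phi.$$
Top forms on $Z$ pull back to zero on $X$. Hence neither side changes when $y$ is replaced by $y+h$ with $h\in k(Z)$. When $y$ is replaced by $hy^c$ with $p\nmid c$, the form on the left is multiplied by $(hy^{c-1})^{1-p}$, and both sides change by the same amount.

Since $\ord_E(\phi+h^p)\leq\ord_Ed\phi+1$, we can choose $h$ to maximize this order. A substitution of the second type then makes $\phi$ either a uniformizer or a unit whose residue is not a $p$-th power. In both cases $\ord_Ed\phi=0$ and $\OO_E[y]$ is a discrete valuation ring, so the claim is the adjunction formula.

Finally, $d\phi=x_0^{-j-1}\eta$, and $\omega_i=\pm x_0^{-j}\omega\,dy/d\phi$, where $\omega$ generates the canonical sheaf of $Z$ in the chart. Q.E.D.\vspace{0.2cm}

{\bf 1.2. Clusters.} The generic point of $\widehat X$ defines a valuation on $\Omega_0(V)$ with residue field $k(X)$. The transcendence degree of an extension of residue fields never exceeds that of the valued fields. Applying this below and above $\Omega_0(h_1,\dots,h_s)$, we see that the residue field of this field has transcendence degree $s$ over $k$. So we may assume that the $h_i$ have algebraically independent residues $\bar h_i\in k(X)$. This may require blowing up $Y$, which does not change $(K_{Y/V}\cdot C)$, because a general free curve avoids any given subset of codimension two.

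Write $h_i=P_i/P_0$, where $P_0,\dots,P_s\in\OO_0[x,y]$ are homogeneous of the same degree $e$ and non-zero on $\widehat X$. Split the coordinates $(x,y)$ into $N$ coordinates $u$ and two coordinates $w$, so that the Jacobian determinant $J$ of the equations of ${\mathcal X}$ with respect to $w$ is non-zero on $\widehat X$. Then $\widehat\omega=\pm du/J$. Multiplying all $P_i$ by $J$ and by a high power of $x_0$, we may assume that
$$x_0J\mid P_0,\qquad e\geq d,\qquad P_i^p=Q_i(x)\ \mbox{ on }\widehat X$$
for some forms $Q_i$.

Let ${\mathcal W}_n$ be the $\OO_0$-scheme of finite type whose points over a ring $R$ are the pairs $(B,\varphi)$, where $B\in R[t]$ is monic of degree $n$, and
$$\varphi\in{\mathcal X}(R[t]/(B^4)),\qquad P_i(\varphi)\in(B)\ \mbox{ for all }i.$$
The {\it cost} of a geometric point of the generic fibre of ${\mathcal W}_n$ is $4Nn$ minus the local dimension of that fibre at the point. It is invariant under affine changes of $t$ and under the scaling of the cone.

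A {\it cluster of degree} $q\geq1$ is a point $(B,\varphi)\in{\mathcal W}_{qe}(\OO)$, where $\OO$ is the valuation ring of an algebraically closed valued extension $\Omega$ of $\Omega_0$, with the following properties.

(C1) Over $\Omega$, the vector $\varphi$ is non-zero at every root of $B$, and the cost is $<sq$.

(C2) Modulo the maximal ideal, $B=t^{qe}$, and the lowest terms of the coordinates of $\varphi$ are $x_i=\xi_it^q+\dots$, $y=\zeta t^{bq}+\dots$, where $(\xi,\zeta)\in\widehat X$ lies over the generic point of $X$.

{\bf Lemma 1.2.} {\it Clusters exist.}

{\bf Proof.} Let $q=\deg C$. Parametrize the generic curve $C$ of the family so that $t=\infty$ goes to the generic point of $V$, and extend the above valuation of $\Omega_0(V)$ to a field of definition. We get a polynomial map $\varphi$ of degree $q$ to the cone over $V$. We normalize its leading coefficients by $\xi_0=1$. Let $B=\prod(t-t_\alpha)^{n_\alpha}$ be the monic multiple of $P_0(\varphi)$. As the $h_i$ are constant on $C$, the polynomial $B$ divides all $P_i(\varphi)$.

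Being a general free curve, $C$ meets the reduced preimage of $\{P_0=0\}$ on $Y$ transversally. Let $E_\alpha$ be the component met at $t_\alpha$. Every $P_i$ has order at least $n_\alpha$ along $E_\alpha$. The arcs on $V$ coming from arcs through $E_\alpha$ form an irreducible set of codimension $a(E_\alpha,V)+1$, see \cite{ELM}. The points $t_\alpha$ can be moved freely, so the cost of $(B,\varphi)$ is at most
$$\sum a(E_\alpha,V)\leq(K_{Y/V}\cdot C)<sq.$$
To obtain (C2), replace $\varphi(t)$ by $\varphi(t/\varepsilon)$ scaled by $\varepsilon^q$, where $\varepsilon$ has large valuation. Q.E.D.

From now on let $q$ be the {\it least} degree of a cluster.

{\bf Lemma 1.3.} {\it There is a point of ${\mathcal W}_{qe}(\OO)$ satisfying {\rm(C1)} whose reduction $(B_0,\varphi_0)$ is given by a polynomial map $\varphi_0\colon\Aff^1\to\widehat X$ with highest terms $(\xi t^q,\zeta t^{bq})$, where $(\xi,\zeta)$ lies over the generic point of $X$. Moreover, $P_0(\varphi_0)$ is a non-zero constant times $B_0$, and $\varphi_0$ is not of the form $(\xi(t-c)^q,\zeta(t-c)^{bq})$.}

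{\bf Proof.} Take a cluster of degree $q$ and represent $\varphi$ by polynomials over $\OO$. In the open unit disc each $x_i$ has $q$ roots, $y$ has $bq$ roots, and $P_0(\varphi)$ has $qe$ roots, which are those of $B$. These roots of the $x_i$ and $y$ are not all equal: otherwise their common value would be a root of $B$, contrary to (C1).

Let $c+\varepsilon\OO$ be the smallest disc containing them. Substitute $c+\varepsilon t$ for $t$ and scale $\varphi$ by $\varepsilon^{-q}$. The new $\varphi$ is integral. Its reduction $\varphi_0$ has the required highest terms, and the roots of its coordinates are not all equal. Since $\deg P_0(\varphi_0)=qe$, all roots of $B$ lie in our disc, so the new $B$ is integral too. The equations of $\widehat X$, evaluated on $\varphi_0$, have degree at most $qd$ and are divisible by $B_0^4$, so they vanish. Q.E.D.\vspace{0.2cm}

{\bf 1.3. The valuations.} Let $W$ be a component of largest dimension of the generic fibre of ${\mathcal W}_{qe}$ through the point of Lemma 1.3. Let $W_0$ be a component of the special fibre of its closure that contains $(B_0,\varphi_0)$. Then $\dim W_0=\dim W$. At the geometric generic point of $W_0$ write $B=\prod(t-t_\alpha)^{n_\alpha}$ with distinct $t_\alpha$, and let $\varphi_\alpha$ be the jet of $\varphi$ at $t_\alpha$, of length $4n_\alpha$. The numbers $c_\alpha=4Nn_\alpha-\trdeg_kk(t_\alpha,\varphi_\alpha)$ satisfy
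\begin{equation}\label{cost}
\sum c_\alpha\leq4Nqe-\dim W_0<sq.
\end{equation}

We now lift these jets to arcs. Take an affine neighbourhood of $(B_0,\varphi_0)$ in $W_0$ on which $P_0(\varphi)/B$ is invertible modulo $B$. Add to $u(\varphi)$ a series $\sum_{i\geq4}B^iz_i(t)$, where the $z_i$ are vectors of polynomials of degree $<qe$ with indeterminate coefficients. Let $R$ be the coordinate ring of the neighbourhood with these indeterminates adjoined.

In the $B$-adic completion of $R[t]$ the Jacobian $J$ divides $B$, while the equations of $\widehat X$ vanish modulo $B^4$. By Newton's method, we can change $w$ by a multiple of $JB^2$ to obtain a point $\widetilde\varphi$ of $\widehat X$ over this completion. Over a field such a correction is unique. Hence $\widetilde\varphi$ specializes to $\varphi_0$ at a suitable field-valued point of $R$.

Let $\gamma_\alpha$ be the expansion of $\widetilde\varphi$ at $t_\alpha$, over the geometric generic point of $R$, and set $\epsilon_\alpha=\ord J(\gamma_\alpha)$. The jets of length $4n_\alpha$ with the same $u$-coordinates as $\varphi_\alpha$ form a scheme whose tangent space at $\varphi_\alpha$ has dimension at most $\epsilon_\alpha$. Therefore $u(\gamma_\alpha)$ is the generic point of an irreducible cylinder of arcs on $\Aff^N$ of codimension at most $c_\alpha+1+\epsilon_\alpha$.

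By \cite[Theorem A]{Zhu}, the order along an irreducible cylinder on a smooth variety over a perfect field is a trivial or divisorial valuation. The field $k(\widehat X)$ is finite over $k(u)$, and $\ord P_0(\gamma_\alpha)=n_\alpha>0$. So $\gamma_\alpha$ defines a divisorial valuation $v_\alpha=\kappa\ord_{\widehat E}$ of $k(\widehat X)$, and
\begin{equation}\label{base}
v_\alpha(P_i)\geq v_\alpha(P_0)=n_\alpha.
\end{equation}
For large $n$, the jets of length $n$ having contact $\kappa$ with a small open subset of $\widehat E$ form a variety of dimension $Nn-\kappa$. The fibres of its map to the jets of $\Aff^N$ have dimension at least $\kappa\ord_{\widehat E}du$: one can perturb a jet by any element of the kernel of the differential modulo $t^n$. Comparing dimensions and using $\widehat\omega=\pm du/J$, we get
\begin{equation}\label{logd}
\kappa(1+\ord_{\widehat E}\widehat\omega)\leq c_\alpha+1.
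\end{equation}

Let $P$ be homogeneous and non-zero on $\widehat X$. Then $P(\varphi_0)$ is a non-zero polynomial of degree $q\deg P$. The dimension of the fibres of the finite $R$-module $R[t]/(B^n,P(\widetilde\varphi))$ is upper semicontinuous. Taking $n$ large, we obtain
\begin{equation}\label{mov}
\sum v_\alpha(P)\leq q\deg P.
\end{equation}

Set $q_\alpha=\min_iv_\alpha(x_i)$, and let $w_\alpha$ be the restriction of $v_\alpha$ to $k(Z)$. It is either trivial or of the form $\kappa_\alpha\ord_{E_\alpha}$.

{\bf Lemma 1.4.} {\it If $w_\alpha$ is trivial, then $c_\alpha\geq sq_\alpha$. Otherwise
$$c_\alpha\geq sq_\alpha+\kappa_\alpha(a(E_\alpha)-\ell(E_\alpha)).$$}

{\bf Proof.} Suppose first that $v_\alpha$ restricts to $\kappa'\ord_{E'}$ on $k(X)$, with $\kappa'\geq1$. Take local coordinates $z_1,\dots,z_M$ with $E'=\{z_1=0\}$. Up to a unit,
$$\widehat\omega=x_i^rz_1^{a(E')+1}\,d\log x_i\wedge d\log z_1\wedge dz_2\wedge\dots\wedge dz_M,$$
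and the wedge product has at most a simple pole along $\widehat E$. By (\ref{logd}), $c_\alpha+1\geq rq_\alpha+\kappa'(a(E')+1)$. It remains to use Lemma 1.1 and $r\geq s$.

Now suppose that $w_\alpha$ is trivial. Then $v_\alpha(P)=q_\alpha\deg P$ for every homogeneous $P$ that is non-zero on $\widehat X$. In particular $n_\alpha=q_\alpha e$, and the jet $\varphi_\alpha$ has the form required in (C2) for the degree $q_\alpha\geq1$. If $q_\alpha=q$, then by specialization $\varphi_0$ has the form excluded in Lemma 1.3. So $q_\alpha<q$.

Choose a point of ${\mathcal W}_{qe}$ over the valuation ring of an algebraically closed field, which is generic in $W$ and reduces to the generic point of $W_0$. Keep only the factor of $B$ whose roots reduce to $t_\alpha$, and restrict $\varphi$ accordingly. The resulting point of ${\mathcal W}_{n_\alpha}$ has transcendence degree over $\Omega_0$ at least that of its reduction over $k$, so its cost is at most $c_\alpha$. The non-vanishing in (C1) is an open condition, so it holds at this point. If $c_\alpha<sq_\alpha$, then a translation of $t$ gives a cluster of degree $q_\alpha<q$, a contradiction. Q.E.D.\vspace{0.2cm}

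{\bf 1.4. The weight system.} We can now prove the main claim of this section.

{\bf Proposition 1.1.} {\it There is a weight system on $Z$ such that the vector $(1,\bar h_1^p,\dots,\bar h_s^p)$ has height zero and
\begin{equation}\label{neg}
\sum\mu(E)(a(E)-\ell(E))<s.
\end{equation}}

{\bf Proof.} Set $q'=q-\sum q_\alpha$. For a form $G(x)$, non-zero on $Z$, its order $w_\alpha(G)$ equals $v_\alpha(G)-q_\alpha\deg G$. By (\ref{mov}), (\ref{cost}) and Lemma 1.4,
$$\sum w_\alpha(G)\leq q'\deg G,\qquad\sum\kappa_\alpha(a(E_\alpha)-\ell(E_\alpha))<sq',$$
where the sums are over the non-trivial $w_\alpha$. Thus $q'\geq0$. If $q'=0$, then the first inequality makes all $w_\alpha$ trivial, contradicting the second. So $q'>0$.

Every prime divisor $D\subset Z$ is cut out by a form $G_D$. Give $E_\alpha$ the weight $\kappa_\alpha/q'$, and give $D$ the weight
$$\deg G_D-\frac1{q'}\sum w_\alpha(G_D)\geq0,$$
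adding the weights when divisors coincide. Then $\sum\mu(E)\ord_EG=\deg G$ for every $G$, so this is a weight system. By (\ref{base}),
$$w_\alpha(Q_i)\geq w_\alpha(Q_0),\qquad\sum w_\alpha(Q_0)=q'\deg Q_0.$$
Hence $(Q_0,\dots,Q_s)$ has height zero. Also, the weight of the second kind vanishes on the components of $\{Q_0=0\}$, in particular on $\{x_0=0\}$. For all other $D$ we have $a(D)-\ell(D)\leq0$. This gives (\ref{neg}). Q.E.D.

\section{Lines on the generic fibre}

In this section we prove Theorem 0.3. We bound the number
$$\delta=\sum\mu(E)a(E)$$
for the weight system of Proposition 1.1 (Subsection 2.1) and pass to the geometric generic fibre (Subsection 2.2). We then construct a large family of rational curves in the fibres (Subsection 2.3) and break these curves into lines (Subsection 2.4).\vspace{0.2cm}

{\bf 2.1. A rough estimate.} Let $F$ be as in Subsection 0.2, and let $E$ be a prime divisor over $F$. Denote by $\chi(E)$ the order of the 2-form $dx_0\wedge df$ along the preimage of $E$ in the punctured cone over a normal model containing $E$.

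{\bf Lemma 2.1.} {\it $\ell(E)\leq\min\left\{\chi(E),\frac{p-1}p(\chi(E)+1),\frac{p-1}p\chi(E)+\nu(E)\right\}$.}

{\bf Proof.} We may assume that $\chi$ is finite. In an affine chart, the components of our 2-form on the cone are $\eta$ and $d\log x_0\wedge\eta$. So either $\beta=\chi$, and the claim is clear, or $\beta=\chi+1$ and $\nu\geq1$. In the second case only the inequality $\ell\leq\chi$ needs a proof.

Let $z$ be a local equation of $E$ and write
$$d(f/x_0^d)=x_0^{-d-1}\eta=z^c\eta_1,\qquad c=\beta-(d+1)\nu.$$
Since $\beta>\chi$, the form $dz\wedge\eta_1$ does not vanish along $E$. As $z^c\eta_1$ is closed, $c\,dz\wedge\eta_1=-z\,d\eta_1$, so $p\mid c$. Thus the positive integer $\beta+(p-1-j)\nu$ is divisible by $p$, and
$$\ell=\beta-\frac{\beta+(p-1-j)\nu}p\leq\beta-1=\chi.$$
Q.E.D.

{\bf Proposition 2.1.} {\it $\delta\leq N/p^2$.}

{\bf Proof.} Let ${\mathfrak c}\subset\OO_Z$ be the ideal of zeros of $dx_0\wedge df$ on the punctured cone over $Z$. By Cramer's rule, $\chi(E)\leq a(E)+\ord_E{\mathfrak c}$.

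Near any point of $Z$ we can choose a chart in which $x_0$ either equals 1 or is a local coordinate $z_M$. Then ${\mathfrak c}$ contains $\partial f/\partial z_i$ for $i<M$. The vanishing of these derivatives at the point, together with the condition that their symmetric Jacobian matrix in $z_1,\dots,z_{M-1}$ has corank $\geq2$, imposes $(M-1)+3>M$ conditions on $f$. Since $f$ is generic, at each of its zeros ${\mathfrak c}$ contains $M-2$ members of a system of local parameters. Therefore $(M-2)\ord_E{\mathfrak c}\leq a(E)+1$, and so $\ord_E{\mathfrak c}\leq2a(E)/(M-2)$.

By Lemma 2.1, $a(E)-\ell(E)\geq a(E)/(2p)-\nu(E)$. Now (\ref{neg}) gives $\delta\leq2p(s+1)\leq4pr\leq N/p^2$. Q.E.D.\vspace{0.2cm}

{\bf 2.2. The geometric generic fibre.} Let $k_0$ be the algebraic closure of $k(\bar h_1^p,\dots,\bar h_s^p)$ in $k(Z)$, and let $k_1$ be its algebraic closure. A non-zero polynomial in the $\bar h_i^p$ has no poles of positive weight, and hence no zeros of positive weight. So all valuations of positive weight are trivial on $k_0$. They are divisors on a normal projective model $Y_0$ of $k(Z)$ over $k_0$, the generic fibre of a model of $Z$. The canonical class of $Y_0$ has degree $\delta-(N+1-b)$.

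Let $Y_1$ be the normalization of $(Y_0\otimes k_1)_{\rm red}$. Its image $F\subset Z\otimes k_1$ has codimension $s$ and satisfies (A1). If a prime divisor $E\subset Y_0$ pulls back to $\sum\epsilon_iE_i$ on $Y_1$, give each $E_i$ the weight $\mu(E)/\sum\epsilon_i$. These weights are Galois invariant, so taking norms shows that they form a weight system on $F$. Degrees and heights are preserved under pull-back. Since $\ell(E_i)\geq\epsilon_i\ell(E)$, the inequality (\ref{neg}) gives
\begin{equation}\label{loss}
\sum\mu(E)\ell(E)>\delta-s\qquad\mbox{on }F.
\end{equation}

By \cite[Theorem 4.2]{Ta} (see also \cite[Theorem 1.1]{JW}), the pull-back of $K_{Y_0}$ is linearly equivalent to $K_{Y_1}$ plus an effective divisor. On the other hand, let $n=\dim F=N-1-s$ and let $z_1,\dots,z_n$ be local coordinates along $E$. The vector $x\wedge\partial_1x\wedge\dots\wedge\partial_nx$ defines the Gauss map, has order $\widehat a(E)$, and transforms as a section of $K_{Y_1}+(n+1)H$, where $H$ is the hyperplane class. Therefore
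\begin{equation}\label{gauss}
\hgt\pi+\sum\mu(E)\widehat a(E)=\deg K_{Y_1}+N-s\leq b-1-s+\delta.
\end{equation}
The inequality of Theorem 0.3 follows from (\ref{loss}) and (\ref{gauss}). It remains to check (A2).

The tangent space of $F$ at the generic point of $Z$ is fixed by all automorphisms of $\overline{k(Z)}$ over $k(Z)$. So the Gauss map of $F$, composed with a power of Frobenius, is the restriction of a rational map $\Gamma$ defined on $Z$.\vspace{0.2cm}

{\bf 2.3. A large family of curves.} Let $\widehat Z$ be the affine cone over $Z$. From now on $q$ denotes an arbitrary positive multiple of $q'$.

{\bf Proposition 2.2.} {\it Given finitely many rational maps $\Sigma$ from $Z$ to projective spaces, there is an irreducible $k$-variety ${\mathcal M}$ of polynomial maps $\Aff^1\to\widehat Z$ of degree $\leq q$ such that
$$\dim{\mathcal M}\geq(N-2b-2\delta)q,$$
the coefficient of $t^q$ defines a dominant map ${\mathcal M}\dashrightarrow Z$, and $\deg(\Sigma\circ\phi)\leq q\hgt\Sigma$ for a general $\phi\in{\mathcal M}$ and each $\Sigma$.}

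{\bf Proof.} Let first $q=q'$. Pass to an integral extension of the ring $R$ of Subsection 1.3 containing the $t_\alpha$, and divide the $x$-coordinates of $\widetilde\varphi$ by $\prod(t-t_\alpha)^{q_\alpha}$. We get a family whose generic member gives at $t_\alpha$ an arc on $\widehat Z\setminus\{0\}$ inducing $w_\alpha$ on $Z$. It specializes to a polynomial map $\phi_1$ of degree $q$, whose leading coefficient lies over the generic point of $Z$. For other $q$, substitute a general polynomial of degree $q/q'$ for $t$. Every valuation $w_\alpha$ is then repeated $q/q'$ times.

Keep only those $\alpha$ for which $E_\alpha$ is exceptional over $Z$. Let $n$ be their number and set $T=\prod(t-t_\alpha)$. The closure of the set of arcs on $Z$ inducing $w_\alpha$ is an irreducible cylinder of codimension $\kappa_\alpha(1+a(E_\alpha))$, see \cite{Zhu}. These codimensions add up to at most $2\delta q$.

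Fix a large $m$. Consider the collections $((t_\alpha),\varphi\bmod T^m)$ in which the $t_\alpha$ are distinct and $\varphi$ at $t_\alpha$ is the truncation of an arc on $\widehat Z\setminus\{0\}$ lying over the corresponding cylinder. Their closure ${\mathcal J}$ is irreducible, of dimension at least $n+Nmn-2\delta q$, and contains the truncation of $\phi_1$.

Now consider pairs consisting of a point of ${\mathcal J}$ and a vector $\phi$ of polynomials of degree $\leq q$ such that
$$g(\phi)=0,\qquad x_i(\phi)\equiv x_i(\varphi)\bmod T^m\ \mbox{ for }i<N.$$
These are $bq+1+Nmn$ equations. So a component through the pair defined by $\phi_1$ has dimension at least $n+(N-b-2\delta)q$. On this component
$$(x_N(\phi)-x_N(\varphi))\,G\equiv0\bmod T^m,$$
where $G$ is the divided difference of $g$ in the variable $x_N$. At our pair $G$ is $(\partial g/\partial x_N)(\phi_1)$, a non-zero polynomial of degree $\leq bq$. Hence $\deg\gcd(G,T^m)\leq bq$ in a neighbourhood. There $\phi\equiv\varphi\bmod T^{m-bq}$, and the fibres of the projection to $\phi$ have dimension at most $n+bq$.

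Let ${\mathcal M}$ be the closure of the image of this projection. It has the required dimension and contains $\phi_1$, which gives the dominance. Write $\Sigma=(G_i)$, where the forms $G_i$ have no common divisor on $Z$. The polynomial $\prod(t-t_\alpha)^{\min_iw_\alpha(G_i)}$ divides all $G_i(\varphi)$ on ${\mathcal J}$, and so it divides all $G_i(\phi)$ if $m$ is large. Its degree is $q(\deg G_i-\hgt\Sigma)$. Q.E.D.\vspace{0.2cm}

{\bf 2.4. Breaking the curves into lines.} Apply Proposition 2.2 to $\Gamma$ and to $(1:\bar h_1^p:\dots:\bar h_s^p)$, with $q$ large and divisible by $p$. Set $n=q-9q/p$ and choose general $t_1,\dots,t_n\in k$. Evaluation at each $t_i$ is a dominant map ${\mathcal M}\dashrightarrow Z$, since this is so at infinity.

Take a component of the geometric generic fibre of the evaluation ${\mathcal M}\to\widehat Z^n$ over its image. Its members take fixed values $o_i$ at $t_i$, each lying over the generic point of $Z$. They can be written as
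$$\phi=\phi_*+\psi\prod(t-t_i),\qquad\deg\psi\leq9q/p,$$
with $\phi_*$ fixed. Let $\Psi$ be a component of the cone at infinity of this affine variety of vectors $\psi$. Then
$$\dim\Psi\geq9Nq/p-2(b+\delta)q.$$
Let $\Psi_i$ be the image of $\Psi$ under evaluation at $t_i$. Any $9q/p+1$ of these values determine $\psi$. Since $2(b+\delta)<9N/(4p)$ and $q$ is large, at most $9q/p$ of the $\Psi_i$ have dimension $\leq\frac34N$. So $\dim\Psi_i>\frac34N$ for at least $(1-18/p)q$ indices.

Let $\psi\in\Psi$ be generic. Over a valued field we can write the generic $\phi$ as $\phi_*+\varepsilon^{-1}\psi_\varepsilon\prod(t-t_i)$, where $\varepsilon$ has positive valuation and $\psi_\varepsilon$ reduces to $\psi$. The reduction of $\phi(t_i+\varepsilon z)$ is the line $o_i+z\psi(t_i)$, up to rescaling $z$. For the indices just found, it is the generic member of a family of lines through $o_i$ of dimension at least $\dim\Psi_i-2>\frac34N-2$.

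The discs $\{t_i+\varepsilon z:\ z\mbox{ integral}\}$ are disjoint, and both of our maps $\Sigma$ are regular at $o_i$. Counting in each disc the preimages of a general hyperplane, we see that the degrees of $\Sigma$ on these lines add up to at most $q\hgt\Sigma$. In particular, the functions $\bar h_1^p,\dots,\bar h_s^p$ are constant on each line, so each line lies in the fibre through $o_i$. By (\ref{gauss}), for one of our indices the Gauss map of that fibre has degree at most
$$\frac p{p-18}(b-1+\delta)\leq b-1+\frac{19N}{p(p-18)}\leq b-1+\frac{20N}{p^2}$$
on the line. As $o_i$ is generic in $Z$, this fibre is a base change of $F$. This proves (A2). Q.E.D. for Theorem 0.3.

\section{Estimates of tangency}

In this section we prove Theorem 0.4. We divide the Pl\"ucker vector of an admissible subvariety $F$ by $dg$ (Subsection 3.1). We then use the generality of $f$ and $g$ to bound two orders of tangency along every divisor over $F$ (Subsections 3.2 and 3.3), and sum the local inequalities (Subsection 3.4).

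Set ${\mathcal K}=k_1(F)$ and $m=2\lambda+2s+1$. Our assumptions give
$$m\leq41N/p^2,\qquad8m+2\leq b,\qquad2^m>N+2.$$
We write $o$ for the generic point of $F$, regarded as a point over $\overline{\mathcal K}$ in an affine chart $\Aff^N$. The differentials $df$ and $dg$ at a point are regarded as vectors in $U$.\vspace{0.2cm}

{\bf 3.1. Division by $dg$.} Expand $g(o+\psi)=g_1(\psi)+\dots+g_b(\psi)$ into homogeneous components. By (A1) their coefficients are algebraically independent. So the scheme $\{g_1=\dots=g_b=0\}\subset\PP^{N-1}$ of lines on $Z$ through $o$ is a non-singular complete intersection. It follows that on {\it every} such line $o+z\psi$, the coefficients of $1,z,\dots,z^{b-1}$ in $dg$ are linearly independent.

{\bf Lemma 3.1.} {\it On such a line let $\sigma_1,\sigma_2$ be polynomials in $z$ of degree $\leq\lambda$ with values in $\Lambda^sU$. If modulo $z^m$ both $dg\wedge\sigma_1$ and $dg\wedge\sigma_2$ are multiples of the same vector by scalar series, then $\sigma_1$ and $\sigma_2$ are proportional over the field of rational functions of $z$.}

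{\bf Proof.} The truncation of $dg$ modulo $z^m$ defines a subbundle $\OO(1-m)\subset U\otimes\OO$ on $\PP^1$. The quotient ${\mathcal Q}$ is a sum of copies of $\OO$ and $\OO(1)$, and the wedge product embeds $\Lambda^s{\mathcal Q}$ as a subbundle of $\Lambda^{s+1}U\otimes\OO(m-1)$.

Consider the section $\sigma_1\otimes\sigma_2-\sigma_2\otimes\sigma_1$ of $(\Lambda^sU)^{\otimes2}\otimes\OO(2\lambda)$. Its image in $(\Lambda^s{\mathcal Q})^{\otimes2}\otimes\OO(2\lambda)$ vanishes to order $m$ at $z=0$. The summands of this bundle have degree at most $2s+2\lambda<m$, so the image is zero. The kernel of the map between these two bundles is filtered by line bundles of degree at most $1-m+(2s-1)+2\lambda<0$. So the section is zero. Q.E.D.

Let $T\subset\PP^{N-1}$ be a component, over $\overline{\mathcal K}$, of the variety of lines through $o$ in the closure of the family (A2). Then $\dim T>\frac34N-2$.

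{\bf Proposition 3.1.} {\it There is a vector $\sigma\in\Lambda^sU$ with coordinates in the perfect closure of ${\mathcal K}$ such that $\pi=dg\wedge\sigma$, and on every line of $T$ the vector $\sigma$ is proportional to a non-zero polynomial of degree $\leq\lambda$.}

{\bf Proof.} Normalize $\pi$ so that one of its coordinates is 1. Let $A$ be the normalization of the homogeneous coordinate ring of $T$, and let $L\leq b-1+\lambda$ be the degree of the Gauss map on the generic line $o+z\psi$ of $T$. Let $c(z)$, with $c(0)=1$, be the least common denominator of the coordinates of $\pi(o+z\psi)$.

As $\pi$ is regular at $o$, the polynomial $c$ divides $c_0(o+z\psi)$ for a polynomial $c_0$ on $\Aff^N$ with $c_0(o)=1$. Hence the coefficients of $c$ are integral over $A$, and so lie in $A$. Thus $\Pi=c\pi$ is a polynomial of degree $L$ in $z$, and its coefficient of $z^i$ lies in $\Lambda^{s+1}U\otimes A_i$. Homogenizing, we regard $\Pi$ as an element of degree $L$ of $\Lambda^{s+1}U\otimes A[w]$, where $w$ is a variable of degree 1. It satisfies $dg\wedge\Pi=0$.

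By the theorem of Hochster and Huneke \cite[Theorem 5.15]{HH}, the graded domain $A$ of characteristic $p$ has a graded integral extension domain $A^+$ on which every homogeneous system of parameters of $A$ is a regular sequence. Since $Z$ is non-singular, the coordinates of $dg$ generate an ideal of $A[w]$ containing such a system. So the Koszul complex $(\Lambda^\bullet U\otimes A^+[w],\,dg\wedge)$ is exact in degrees less than $\dim A$. As $s+1<\dim A$, we get $\Pi=dg\wedge\widetilde\sigma$, with $\widetilde\sigma$ homogeneous of degree $L-b+1\leq\lambda$.

Evaluate this identity at points of ${\rm Spec}\,A^+$. On every line $R$ of $T$ we obtain
\begin{equation}\label{div}
dg\wedge\sigma_R(z)=c_R(z)\pi,\qquad\deg\sigma_R\leq\lambda,\qquad c_R(0)=1.
\end{equation}
Moreover $\sigma=\sigma_R(0)$ does not depend on $R$, because $A^+_0=\overline{\mathcal K}$.

Any conjugate of $T$ over ${\mathcal K}$ meets $T$, since $2\dim T>N-1$. By Lemma 3.1, on a common line the two ratios $\sigma_R/c_R$ coincide. So $\sigma$ is Galois invariant, that is, defined over the perfect closure of ${\mathcal K}$.

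Finally, let $R$ be generic in $T$ and let $o'$ be a generic point of $R$. Both $(o,R)$ and $(o',R)$ are generic points of the universal line of the family (A2). So there is also a solution of degree $\leq\lambda$ on $R$, normalized at $o'$, whose value at $o'$ is proportional to $\sigma(o')$. By Lemma 3.1 it is proportional to $\sigma_R$. Thus $\sigma$ and $\widetilde\sigma$ are proportional on the generic line of $T$. A Frobenius power of $\sigma$ is regular and non-zero at $o$, so the same holds on every line of $T$. Q.E.D.\vspace{0.2cm}

{\bf 3.2. Points with the same valuation.} Set $\pi'=dx_0\wedge\pi$ and $\sigma'=dx_0\wedge\sigma$. They are non-zero, since $F\not\subset\{x_0=0\}$. For a prime divisor $E$ over $F$ define, with the coordinates normalized at $E$,
$$\tau_g=\ord_E(dg\wedge\sigma')-\ord_E\sigma',\qquad\tau_f=\ord_E(df\wedge\pi')-\ord_E\pi'.$$

{\bf Proposition 3.2.} {\it Both $\tau_g$ and $\tau_f$ are at most $8m\lfloor4\widehat a(E)/N\rfloor$.}

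The proof occupies this subsection and the next. Set $\epsilon=\lfloor4\widehat a(E)/N\rfloor$ and fix a rational number $\rho>2\epsilon$. Let $\Omega$ be the completed algebraic closure of ${\mathcal K}$ with respect to $\ord_E$, with valuation $v$. Take the affine chart in which $o$ is integral, and let ${\mathcal C}\subset F$ be the union of the lines of $T$.

{\bf Lemma 3.2.} {\it There are $n>(N+2)\binom{N+m}m$ points $o_1,\dots,o_n\in{\mathcal C}(\Omega)$ such that:

{\rm(i)} evaluation at $o_i$ is an embedding ${\mathcal K}\to\Omega$ inducing $\ord_E$;

{\rm(ii)} $v(o_i-o)=\rho$, and the reductions $\bar\psi_i\in\PP^{N-1}$ of the directions $o_i-o$ impose independent conditions on forms of degree $2m$.}

{\bf Proof.} Take \'etale coordinates $w_1,w_2,\dots$ at the generic point of $E$, with $E=\{w_1=0\}$. The $\Omega$-points of the model that have the same reduction as $o$ are parametrized by the increments $\Delta w$ of positive valuation. Those with $\Delta w_1=0$ satisfy (i), because every non-zero element of ${\mathcal K}$ is a power of $w_1$ times a unit of $\OO_E$.

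The map from the polydisc $\{\Delta w_1=0\}$ to $\Aff^N$ is given by power series with integral coefficients. The valuations of the elementary divisors of its linear part add up to at most $\widehat a(E)$. So fewer than $N/4$ of them exceed $\epsilon$. Diagonalize the linear part by unimodular changes of coordinates, and set to zero the variables belonging to those elementary divisors. With the origin at $o$, the map takes the form
$$u\mapsto(Du+Q(u),\,Q'(u)),$$
where $D$ is diagonal with entries of valuation $\leq\epsilon$, and $Q,Q'$ are integral series of order $\geq2$.

As $\rho>2\epsilon$, the contraction principle solves $Du+Q(u)=\xi$ analytically on the ball $v(\xi)\geq\rho$, with $v(u)\geq\rho-\epsilon$. We obtain a closed analytic submanifold $S$ of the closed ball $\{v(x-o)\geq\rho\}\subset\Aff^N$. It contains $o$, has codimension $<N/4+1$ in $F$, and all its points satisfy (i).

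Since $F$ is non-singular at $o$ and $\dim{\mathcal C}>\frac34N-1$, the affinoid $S\cap{\mathcal C}$ has dimension $>N/2-2$. A closed analytic subset of a closed ball maps onto a closed subset of the same dimension in the reduction of the ball \cite[6.3 and 7.1.5]{BGR}. So the reduced directions fill a set of dimension at least $n_0=\lceil N/3\rceil$ in $\PP^{N-1}$. Such a set contains $n=\binom{n_0+2m}{2m}$ points imposing independent conditions in degree $2m$. Finally,
$$n\geq\left(\frac{n_0}{2m}\right)^m\binom{n_0+m}m\geq6^m\cdot3^{-m}\binom{N+m}m>(N+2)\binom{N+m}m.$$
Q.E.D.\vspace{0.2cm}

{\bf 3.3. Counting parameters.} Near $o$ write $F$ as a graph over a coordinate subspace. Let $\Lambda\subset\Omega$ be the field generated over ${\mathbb F}_p$ by the coordinates of $o,o_1,\dots,o_n$, the coefficients of $g_1,\dots,g_m$, and the Taylor coefficients of order $\leq m$ of that graph. Then
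\begin{equation}\label{few}
\trdeg\Lambda\leq(N+2)\binom{N+m}m+Nn<(N+1)n.
\end{equation}
On the line through $o$ and $o_i$, the relation $dg\wedge\sigma_R\equiv c\pi\bmod z^m$ is a linear system over $\Lambda$ in the unknowns $\sigma_R$ (of degree $\leq\lambda$) and $c$. By (\ref{div}) it has a solution with $\sigma_R\neq0$, and hence has one over $\Lambda$. By Lemma 3.1 and Proposition 3.1, $\sigma(o_i)$ is therefore proportional to a vector defined over $\Lambda$.

Set $l=4m+1$. We use two sets of linear conditions. In both, a form is described by its Taylor components at $o$, which is a unimodular change of coordinates over $\Lambda$.

First, the lines lie on $Z$, so
\begin{equation}\label{exact}
g_c(o_i-o)=0,\qquad l<c\leq2l,\quad1\leq i\leq n.
\end{equation}
Note that $2l\leq b$. By Lemma 3.2, (ii), these $ln$ equations can be scaled to have integral coefficients and independent reductions.

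Second, let $\theta_i$ be primitive integral vectors in $\Lambda^{s+1}U$ or $\Lambda^{s+2}U$. On forms $h$ of degree $b$ or $d$ consider the integral linear map
\begin{equation}\label{approx}
h\mapsto\bigl(dh(o_i)\wedge\theta_i\bigr)_{1\leq i\leq n}.
\end{equation}
On the Taylor component $h_l$ it equals a scalar of valuation $(l-1)\rho$ times an integral map. We claim that the reduction of the latter has rank at least $(N-s-3)n$. Let $u_i$ be a form of degree $2m$ vanishing at all our reduced directions except $\bar\psi_i$. Take $h_l=u_i^2h'$, where $h'$ is linear and vanishes at $\bar\psi_i$. Its differential is zero at the other directions, and at $\bar\psi_i$ it runs through a space of dimension $N-1$. The kernel of the wedge product with the reduction of $\theta_i$ has dimension at most $s+2$, which proves the claim.

We use the following consequence of the Smith normal form over a valuation ring. Suppose that some columns of an integral matrix form a scalar of valuation $\gamma$ times an integral matrix whose reduction has rank $\geq R$. Then at least $R$ elementary divisors have valuation $\leq\gamma$. So if the image of an integral vector has valuation $>\gamma$, then the reduction of that vector satisfies $R$ independent linear equations over the residue field.

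Assume that $\tau_g>(l-1)\rho$. Take $\theta_i$ proportional to $\sigma'(o_i)$ and defined over $\Lambda$. By Lemma 3.2, (i), the image of $g$ under (\ref{approx}) has valuation $\tau_g$. Append the equations (\ref{exact}), scaled to valuation $(l-1)\rho$. On the Taylor components of degrees $l,\dots,2l$, the combined matrix is a scalar of valuation $(l-1)\rho$ times an integral matrix with block diagonal reduction, of rank at least
$$(N-s-3+l)n\geq(N+1)n.$$
So the reduction of $g$ satisfies at least $(N+1)n$ independent linear equations over the residue field of $\Lambda$. By (\ref{few}), that field has transcendence degree less than $(N+1)n$. But $v$ is trivial on $k$, so the reductions of the coefficients of $g$ are algebraically independent over ${\mathbb F}_p$. This is a contradiction.

Assume now that $\tau_f>(l-1)\rho$, possibly $\tau_f=\infty$. Let $\Lambda'$ be obtained from $\Lambda$ by adjoining the coefficients of $g$, and let $n_g$ be their number. By (\ref{few}) and (\ref{exact}),
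$$\trdeg\Lambda'<n_g+(N+1-l)n\leq n_g+(N-s-3)n.$$
Take $\theta_i$ proportional to $\pi'(o_i)$; it can be defined over $\Lambda'$, since $\pi'=-dg\wedge\sigma'$. As above, the reduction of $f$ satisfies $(N-s-3)n$ independent linear equations over the residue field of $\Lambda'$. That field contains the coefficients of $g$. This contradicts the joint algebraic independence of the coefficients of $f$ and $g$.

Thus $\tau_g,\tau_f\leq4m\rho$ for every rational $\rho>2\epsilon$. Q.E.D. for Proposition 3.2.\vspace{0.2cm}

{\bf 3.4. End of the proof.} Set $\tau_0=\ord_E\pi'-\ord_E\pi\geq0$. Since $\pi'=-dg\wedge\sigma'$ and $dg$ has degree $b-1$,
\begin{equation}\label{sum}
\hgt\pi=b-1+\hgt\sigma'+\sum\mu(E)(\tau_0-\tau_g)\geq b-1+\sum\mu(E)(\tau_0-\tau_g).
\end{equation}
Consider the lattice of all vectors in $\OO_E^{N+1}$ tangent to the cone over $F$. On this lattice the form $dx_0\wedge df$ has order $\tau_0+\tau_f$. The tangent lattice of the punctured cone over a normal model containing $E$ is a sublattice of colength $\widehat a=\widehat a(E)$. Hence
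$$\chi(E)\leq\widehat a+\tau_0+\tau_f.$$
We claim that for every $E$
\begin{equation}\label{local}
\widehat a+\tau_0-\tau_g-\ell(E)\geq0.
\end{equation}
If $\widehat a<N/4$, then $\tau_f=\tau_g=0$ by Proposition 3.2, and (\ref{local}) follows from the bound $\ell\leq\chi$ of Lemma 2.1. If $\widehat a\geq N/4$, then
$$\tau_f+\tau_g\leq\frac{64m}N\widehat a\leq\frac{2624}{p^2}\widehat a\leq\frac{\widehat a}{2p}.$$
In this case the bound $\ell\leq\frac{p-1}p(\chi+1)$ shows that the left hand side of (\ref{local}) is at least
$$\frac{\widehat a}p-\tau_f-\tau_g-1\geq\frac{\widehat a}{2p}-1>0.$$
Summing (\ref{local}) with the weights $\mu(E)$ and using (\ref{sum}), we obtain Theorem 0.4. This completes the proof of Theorems 0.2 and 0.1.

\end{document}
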